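\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\mint}{\mathop{\int\hskip-1.05em-\,\!\!\!}\nolimits}

\title[Interpolative vertical bounds for systems]{Interpolative vertical bounds for nonlinear systems in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35H20, 35J47, 35J92}
\keywords{Regularity, Heisenberg group, $p$-Laplace system}

\begin{document}

\begin{abstract}
In the first Heisenberg group, solutions to general nonlinear systems with $p$-growth have everywhere H\"older continuous horizontal gradient, for all $1<p<\infty$. This includes the $p$-Laplace system, and fails for general systems in the higher Heisenberg groups. There we prove an interpolation property of the $p$-Laplace system: the horizontal gradient is H\"older continuous exactly when the solution is H\"older continuous in the vertical variable with an exponent above $1/2$. We verify this condition for an explicit interval of exponents $p$ in every dimension.
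\end{abstract}

\maketitle

\section{Introduction}
Our subject is the everywhere regularity of vector valued solutions to
\begin{equation}\label{sys}
\sum_{i=1}^{2n}X_i\,a_i(Xu)=0\qquad\text{in }\Omega\subset\He^n .
\end{equation}
The Heisenberg group $\He^n$ is $\R^{2n}\times\R$, with points $x=(y,t)$ and product
$$
(y,t)(y',t')=\Big(y+y',\,t+t'+\tfrac12\sum_{i,l}J_{il}y_iy'_l\Big),\qquad J=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.
$$
The left invariant fields $X_l=\partial_{y_l}+\frac12\sum_iJ_{il}y_iT$, where $T=\partial_t$, satisfy $[X_i,X_l]=J_{il}T$. The set $\Omega$ is open, $u$ takes values in $\R^N$, and $Xu=(X_1u,\dots,X_{2n}u)$ is its horizontal gradient. The homogeneous dimension is $Q=2n+2$. The model case is the $p$-Laplace system
\begin{equation}\label{plap}
\sum_{i=1}^{2n}X_i\big(|Xu|^{p-2}X_iu\big)=0,\qquad 1<p<\infty .
\end{equation}

\begin{definition}
We write $u\in HW^{1,p}_{\loc}(\Omega,\R^N)$ when $u,Xu\in L^p_{\loc}$. Such a map is a solution to \eqref{sys} if $\int_\Omega a(Xu)\cdot X\phi\dx=0$ for all $\phi\in C^\infty_0(\Omega,\R^N)$.
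\end{definition}

Euclidean systems have H\"older continuous gradients in two classical situations. One is the plane, where no special structure is needed; this goes back to Morrey \cite{Mo}. The other is the $p$-Laplace system, by the theorem of Uhlenbeck \cite{Uh}; see \cite{AF} for $p<2$. General systems in three variables can have singular solutions \cite{SY}.

In $\He^n$ the scalar case $N=1$ is well understood. After the work in \cite{Ca,Do,MM,MZZ}, H\"older continuity of $Xu$ was proved for all $p$ by Zhong \cite{Zh} and by Mukherjee and Zhong \cite{MZ}. Citti and Mukherjee \cite{CM} extended it to vector fields of step two. For nonlinear systems, the results we are aware of give regularity only outside a closed null set \cite{CG,Fo}. Everywhere regularity for \eqref{plap} is listed as an open problem by Capogna, Citti and Zhong \cite[Open problem (ii)]{CCZ}.

The obstruction lies in the vertical direction. The scalar proofs test the differentiated equation with arbitrarily high powers of $Tu$, which is a form of the maximum principle. For systems this produces terms with no sign. Uhlenbeck's structure does not remove them, as it involves only the horizontal derivatives.

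De Filippis and Mingione \cite{DM} met a similar lack of maximum principle for vectorial integrals with $(p,q)$-growth. They showed that a H\"older bound on the minimizer can be interpolated with finite difference estimates, and so be converted into integrability of the gradient. Theorem \ref{t2} borrows the idea of assuming such a bound, here in the vertical variable. We give a complete answer to the regularity problem when $n=1$, and a partial one when $n\ge2$.

\subsection{Statements of the results}
We assume that $a\colon\R^{N\times2n}\to\R^{N\times 2n}$ satisfies
\begin{equation}\label{ass}
\begin{cases}
\big(a(z_1)-a(z_2)\big)\cdot(z_1-z_2)\ge\nu(\mu^2+|z_1|^2+|z_2|^2)^{(p-2)/2}|z_1-z_2|^2\\[3pt]
|a(z_1)-a(z_2)|\le L(\mu^2+|z_1|^2+|z_2|^2)^{(p-2)/2}|z_1-z_2|
\end{cases}
\end{equation}
for $z_1\neq z_2$, where $1<p<\infty$, $0\le\mu\le1$ and $0<\nu\le L$. No radial or variational structure is required. System \eqref{plap} is covered, with $\mu=0$. Balls and H\"older continuity refer to the Carnot--Carath\'eodory distance $d$. We set
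$$
V(z)=V_\mu(z):=(\mu^2+|z|^2)^{(p-2)/4}z,\qquad
\Phi(x_0,\rho):=\mint_{B_\rho(x_0)}\big|V(Xu)-(V(Xu))_{B_\rho(x_0)}\big|^2\dx .
$$
The main result is a version of Morrey's theorem on a space of topological dimension three and homogeneous dimension four.

\begin{theorem}\label{t1}
Let $n=1$, $N\ge1$, and let $u$ solve \eqref{sys} under assumptions \eqref{ass}. Then $Xu$ is locally H\"older continuous in $\Omega$. Moreover, there are $\alpha\in(0,1)$ and $c\ge1$, depending only on $N,p,\nu,L$, such that
\begin{equation}\label{main}
\Phi(x_0,\rho)\le c\,(\rho/R)^{2\alpha}\,\Phi(x_0,R)
\end{equation}
whenever $B_R(x_0)\Subset\Omega$ and $0<\rho\le R$.
\end{theorem}

In particular, Uhlenbeck's theorem holds in $\He^1$ for all $1<p<\infty$. For general systems Theorem \ref{t1} is false when $n\ge2$; see Section \ref{more}. H\"older continuous coefficients can also be allowed.

\begin{corollary}\label{c1}
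Let $n=1$. Suppose that $a(x,\cdot)$ satisfies \eqref{ass} for every $x\in\Omega$, and that
$$|a(x,z)-a(x',z)|\le L\,d(x,x')^{\alpha_1}(\mu^2+|z|^2)^{(p-1)/2}$$
for some $\alpha_1\in(0,1]$. Then every solution $u\in HW^{1,p}_{\loc}$ to $\sum_iX_ia_i(x,Xu)=0$ has locally H\"older continuous horizontal gradient.
\end{corollary}

By Darboux's theorem, this covers the $p$-Laplace system on every three-dimensional contact sub-Riemannian manifold with a smooth volume form.

We turn to \eqref{plap} in arbitrary dimension. Let $\tau_hf(y,t):=f(y,t+h)-f(y,t)$. For $0\le\gamma\le1$ and $1\le m\le\infty$, we write $u\in N_T^{\gamma,m}$ if every compact $K\subset\Omega$ admits $H,h_0>0$ such that
$$
\|\tau_hu\|_{L^m(K)}\le H|h|^\gamma\qquad\text{for }|h|\le h_0 .
$$
Thus $N_T^{\gamma,\infty}$ expresses local $\gamma$-H\"older continuity in $t$. The interpolation property reads as follows.

\begin{theorem}\label{t2}
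Let $n\ge1$, and let $u$ solve \eqref{plap}. Assume that $u\in N_T^{\gamma,m}$ for some $\gamma>1/2$ and $m\in[p,\infty]$. Then $Xu\in L^m_{\loc}$. If in addition $2\gamma-1>Q/m$, then $Xu$ is locally H\"older continuous.

In particular, $Xu$ is locally H\"older continuous if and only if $u$ is locally H\"older continuous in $t$ with an exponent larger than $1/2$.
\end{theorem}

The assumption of Theorem \ref{t2} can be bootstrapped in an explicit range.

\begin{theorem}\label{t3}
Let $n\ge2$, and let $u$ solve \eqref{plap}. If
\begin{equation}\label{range}
\frac{2p}{(\sqrt{p-1}-1)^2}>\max\big\{2n,\ n(p-2),\ 2n+4-p^2\big\},
\end{equation}
where the left-hand side is $+\infty$ for $p=2$, then $Xu$ is locally H\"older continuous.
\end{theorem}

For every $n$, condition \eqref{range} holds on an interval around $p=2$. This interval contains $[6/5,11/2]$ when $n=2$, and $[2,4]$ when $n\le7$. We do not know whether solutions to \eqref{plap} are always regular when $n\ge2$ and \eqref{range} fails.

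\subsection{Novelties and techniques}
The system solved by $\tau_hu$ is unbalanced, like those with $(p,q)$-growth. For $p>2$ it is coercive in $|X\tau_hu|^p$, but its growth involves the weight $|Xu|^{p-2}$, which $\tau_hu$ does not control. Some steps resemble those of \cite{DM}: we approximate, prove Caccioppoli inequalities for finite differences, and interpolate with a lower order bound. In \cite{DM} the H\"older bound is passed to the approximating maps by a nonlocal penalization. Here the nonlocal quantity, a vertical average of differences, is the remainder in an estimate for $u$ itself. A local approximation therefore suffices.

That estimate is Proposition \ref{p2}. It says that the excess decays at a Euclidean rate up to a purely vertical remainder, and it gives Theorem \ref{t2}. For Theorem \ref{t1} we use that $\int|TV(Xu)|^2\dx$ is scale invariant exactly when $Q=4$. The weighted Poincar\'e inequality needed for Widman's hole filling \cite{Wi} is not available. We replace it by the multiplicative inequality \eqref{hole}, and iterate the vertical energy together with the excess. The closest precedent is the theorem of Ne\v cas and \v Sver\'ak \cite{NS} on nondegenerate parabolic systems in two space variables, where time has the role of $t$.

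Some other devices are borrowed. Closing second order estimates through $|Tu|\le2|XXu|$ comes from the scalar theory \cite{MM,MZZ,Zh}. The iteration of vertical differences is due to Capogna \cite{Ca} and Domokos \cite{Do}. Testing with powers of differences is as in \cite{BLS,DM2}, and the angle condition in Step 8 is of Cordes type.

\section{Preliminaries}
\subsection{Notation}
Unless otherwise stated, $c\ge1$ depends only on $n,N,p,\nu,L$ and may change from line to line. Centres of balls are omitted when they are clear, and $(f)_B$ is the average of $f$ over $B$. Lebesgue measure is invariant under left and right translations, and $|B_\rho|=|B_1|\rho^Q$. Left translations and the scaling $u\mapsto u(\rho y,\rho^2t)/\rho$ preserve \eqref{sys}. The map $V_\mu$ is a homeomorphism with locally H\"older continuous inverse, and
\begin{equation}\label{V}
|V_\mu(z_1)-V_\mu(z_2)|^2\approx(\mu^2+|z_1|^2+|z_2|^2)^{(p-2)/2}|z_1-z_2|^2 .
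\end{equation}
We use the Poincar\'e inequality $\|f-(f)_{B_\rho}\|_{L^s(B_\rho)}\le c(n,s)\rho\|Xf\|_{L^s(B_\rho)}$ for $1\le s<\infty$ \cite{Je}. We also use the Sobolev embedding $HW^{1,p}_{\loc}\subset L^{pQ/(Q-p)}_{\loc}$ for $p<Q$, and Campanato's characterization of H\"older continuity.

Euclidean balls of $\R^{2n}$ are denoted by $D_\rho$. If $f\ge0$ depends only on $y$, then
\begin{equation}\label{slice}
\frac{\rho^2}{c}\int_{D_{\rho/2}(y_0)}f\,\mathrm dy\le\int_{B_\rho(y_0,t_0)}f\dx\le c\rho^2\int_{D_\rho(y_0)}f\,\mathrm dy .
\end{equation}
If $u$ depends only on $y$, then $Xu=Du$. In this case \eqref{sys} is equivalent to $\operatorname{div}a(Du)=0$, because the vertical part of $X\phi$ integrates to zero in $t$.

\subsection{Fractional spaces and auxiliary results}
\begin{lemma}\label{l1}
Let $1\le m<\infty$, and let $K\subset K'$ be compact subsets of $\Omega$, with $K$ in the interior of $K'$.
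\begin{itemize}
\item[(a)] If $f\in HW^{1,1}_{\loc}$, then $\|\tau_hf\|_{L^m(K)}\le4|h|^{1/2}\|Xf\|_{L^m(K')}$ for small $h$.
\item[(b)] If $u\in N_T^{0,m}$ and $\|\tau_h^2u\|_{L^m}\le C|h|^{\gamma'}$ locally for small $h$, then $u\in N_T^{\gamma,m}$ for all $\gamma<\min\{\gamma',1\}$.
\item[(c)] If $u\in N_T^{\gamma_0,m_0}\cap N_T^{\gamma_1,m_1}$ and $0<\vartheta<1$, then $u\in N_T^{\gamma,m}$ for $\gamma=(1-\vartheta)\gamma_0+\vartheta\gamma_1$ and $1/m=(1-\vartheta)/m_0+\vartheta/m_1$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), write $(0,h)$ as a commutator of two horizontal elements of length $|h|^{1/2}$, and integrate $Xf$ along the four segments. For (b), iterate $2\tau_h=\tau_{2h}-\tau_h^2$ to get
$$\tau_hu=2^{-k}\tau_{2^kh}u-\sum_{i<k}2^{-i-1}\tau^2_{2^ih}u,$$
and choose $2^k|h|\approx h_0$. Part (c) is H\"older's inequality.
\end{proof}

\begin{lemma}\label{l2}
Let $A_k,E_k,M\ge0$, $C\ge1$, $s>0$ and $\theta\in(0,1)$ satisfy
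$$
E_{k+1}\le\tfrac12E_k+C\theta^{ks}(A_k+E_k+M),\qquad A_{k+1}\le A_k+CE_k .
$$
Then $A_k+\theta^{-ks'}E_k\le C'(A_0+E_0+M)$ for all $k$, where $s'>0$ and $C'$ depend only on $C,s,\theta$.
\end{lemma}
\begin{proof}
The numbers $Y_k=A_k+2CE_k+M$ satisfy $Y_{k+1}\le(1+2C^2\theta^{ks})Y_k$, so they are bounded by a multiple of $Y_0$. The first inequality then gives the decay of $E_k$.
\end{proof}

The next lemma collects the Euclidean results that we need.

\begin{lemma}\label{l3}
Let $W\in L^2(D_r,\R^{N\times2n})$ satisfy one of the following conditions.
\begin{itemize}
\item[(a)] $n=1$, $W\in W^{1,2}_{\loc}$, and for all discs $D_\rho\subset D_r$,
$$\int_{D_{\rho/4}}|DW|^2\,\mathrm dy\le c_0\rho^{-2}\int_{D_\rho}|W-(W)_{D_\rho}|^2\,\mathrm dy .$$
\item[(b)] $W-V_0(Dv)$ is constant, where $v$ solves the Euclidean $p$-Laplace system.
\item[(c)] $W=Dv$ and $\operatorname{div}(\mathcal ADv)=0$, where $\mathcal A$ is constant and symmetric, with eigenvalues between $1$ and $p-1$.
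\end{itemize}
Then $[W]_{0,\alpha_0;D_{r/2}}\le cr^{-\alpha_0}(\mint_{D_r}|W|^2\,\mathrm dy)^{1/2}$, where $\alpha_0\in(0,1)$ and $c$ depend only on $n,N,p,c_0$.
\end{lemma}
\begin{proof}
In case (a), the Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter 6]{Gi} bound $DW$ in $L^s(D_{r/2})$ for some $s>2$, and Morrey's embedding applies. In case (b), the mean square oscillation of $V_0(Dv)$ on $D_\rho$ is at most $c(\rho/\rho')^{2\alpha_0}$ times that on a concentric larger ball $D_{\rho'}$; see \cite{Uh,AF} and, in this form, \cite{DSV}. Case (c) is classical.
\end{proof}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}
Steps 1--4 hold for every $n$ and every system satisfying \eqref{ass}. Step 5 contains the decay estimates. Theorem \ref{t1} is proved in Step 6, Theorem \ref{t2} in Step 7, and Theorem \ref{t3} in Steps 8 and 9.

\subsection{Step 1: Approximation}
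Fix $B_R\Subset\Omega$. Let $a_j$ be the standard mollification of $a$ at scale $1/j$, and put $\mu_j=\mu+1/j$ and $V_j=V_{\mu_j}$. By \eqref{ass},
\begin{equation}\label{aj}
\partial a_j(z)\zeta\cdot\zeta\ge c^{-1}(\mu_j^2+|z|^2)^{\frac{p-2}2}|\zeta|^2,\qquad
|\partial a_j(z)|\le c(\mu_j^2+|z|^2)^{\frac{p-2}2}.
\end{equation}
Hence $a_j$ satisfies \eqref{ass} with $\mu_j$ in place of $\mu$ and with constants independent of $j$. We set
$$
\nabla=(Z_1,\dots,Z_{2n+1}):=(X,T),\qquad q:=\max\{p,2\},\qquad b(\zeta):=(1+|\zeta|^2)^{\frac{q-2}2}\zeta .
$$
Extending $J$ by zeros, we have $[Z_i,Z_l]=J_{il}T$ for all indices.

Take maps $\tilde u_j$, smooth near $\overline{B_R}$, with $\tilde u_j\to u$ in $HW^{1,p}(B_R)$. Choose $\eps_j>0$ such that $\eps_j\int_{B_R}(1+|\nabla\tilde u_j|^2)^{q/2}\dx\to0$. By the theory of monotone operators, there is $u_j\in\tilde u_j+W^{1,q}_0(B_R,\R^N)$ such that
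\begin{equation}\label{approx}
\int_{B_R}\big[a_j(Xu_j)\cdot X\phi+\eps_jb(\nabla u_j)\cdot\nabla\phi\big]\dx=0\qquad\text{for all }\phi\in W^{1,q}_0(B_R,\R^N).
\end{equation}
Test both \eqref{approx} and \eqref{sys} with $\phi=u_j-\tilde u_j$. We use \eqref{V}, the convexity of $(1+|\zeta|^2)^{q/2}$, and the convergence $a_j(X\tilde u_j)\to a(Xu)$ in $L^{p'}$. This gives
$$
\int_{B_R}\big[|V_j(Xu_j)-V_j(X\tilde u_j)|^2+\eps_j(1+|\nabla u_j|^2)^{q/2}\big]\dx\le o(1)\big(1+\|Xu_j\|_{L^p(B_R)}\big).
$$
It follows first that $Xu_j$ is bounded in $L^p$, and then that
\begin{equation}\label{conv}
V_j(Xu_j)\to V(Xu)\ \text{ in }L^2(B_R),\qquad \eps_j\int_{B_R}(1+|\nabla u_j|^2)^{q/2}\dx\to0 .
\end{equation}

For fixed $j$, \eqref{approx} is a nondegenerate Euclidean elliptic system with standard $q$-growth and smooth dependence on $x$. The usual difference quotient argument \cite[Chapter 8]{Gi} gives $(1+|Du_j|^2)^{(q-2)/2}|D^2u_j|^2\in L^1_{\loc}$. In particular, $a_j(Xu_j)$ and $b(\nabla u_j)$ belong to $W^{1,q'}_{\loc}$, and the chain rule applies to them.

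\subsection{Step 2: Differentiating the system}
Fix a ball $B_{2\rho}\subset B_R$, with any centre, and a matrix $\xi\in\R^{N\times2n}$. Write $v=u_j$, and let $g(x)=v(x)-\xi y-\mathrm{const}$ have zero average on $B_{2\rho}$. Then $Xg=Xv-\xi$ and $Tg=Tv$. Put
$$
\sigma:=a_j(Xv)-a_j(\xi),\qquad S:=(\sigma,0)+\eps_jb(\nabla v),
$$
so that $\sum_iZ_iS_i=0$. We claim that, for each $l\le2n+1$ and each nonnegative $\psi\in C_0^\infty(B_{2\rho})$,
\begin{equation}\label{diff}
\int\psi\,Z_lS\cdot Z_l\nabla v\dx\le-\sum_i\int\Big[Z_i\psi\,Z_lS_i\cdot Z_lg+J_{il}\psi\big(Z_lS_i\cdot Tg+TS_i\cdot Z_lg\big)\Big]\dx .
\end{equation}
Let $f^h(x)=f(x\exp(hZ_l))$ and $\Delta f=(f^h-f)/h$. Then $Z_i\Delta f=\Delta Z_if+J_{il}(Tf)^h$, and therefore $\sum_iZ_i\Delta S_i=\sum_iJ_{il}(TS_i)^h$. Multiply this by $\psi\Delta g\in W_0^{1,q}$ and integrate by parts:
$$
\int\psi\,\Delta S\cdot\Delta\nabla v\dx=-\sum_i\int\Big[Z_i\psi\,\Delta S_i\cdot\Delta g+J_{il}\psi\big(\Delta S_i\cdot(Tg)^h+(TS_i)^h\cdot\Delta g\big)\Big]\dx .
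$$
The integrand on the left is nonnegative by monotonicity, so Fatou's lemma applies as $h\to0$. The right-hand side converges because $S\in W^{1,q'}_{\loc}$ and $g\in W^{1,q}$. This proves \eqref{diff}.

\subsection{Step 3: Caccioppoli type inequalities}
Take $\eta\in C_0^\infty(B_{2\rho})$ with $0\le\eta\le1$, $\eta=1$ on $B_\rho$, and $\rho|X\eta|+\rho^2|XX\eta|+\rho^2|T\eta|\le c$. Define
\begin{gather*}
\mathsf w:=(\mu_j^2+|Xv|^2)^{\frac{p-2}2},\qquad \mathsf w_0:=\eps_j(1+|\nabla v|^2)^{\frac{q-2}2},\\
\mathcal H_j:=\mathsf w|XXv|^2+\mathsf w_0|X\nabla v|^2,\qquad \mathcal T_j:=\mathsf w|TXv|^2+\mathsf w_0|T\nabla v|^2,
\end{gather*}
and
$$
\mathbf H:=\int\eta^4\mathcal H_j\dx,\qquad \mathbf T:=\int\eta^6\mathcal T_j\dx,\qquad \mathbf G:=\int_{B_{2\rho}}|V_j(Xv)-V_j(\xi)|^2\dx .
$$
These integrals are finite. Let $\mathbf T'\le\mathbf T$ be the integral of $\eta^6\mathcal T_j$ over the support of $\nabla\eta$. Below, $o(1)\to0$ as $j\to\infty$ with the ball and $\xi$ fixed. By \eqref{aj}, \eqref{conv} and $T=[X_1,X_{n+1}]$, we have
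\begin{equation}\label{pw}
\begin{gathered}
|X\sigma|^2\le c\,\mathsf w\mathcal H_j,\qquad|T\sigma|^2\le c\,\mathsf w\mathcal T_j,\qquad \mathsf w|Tv|^2\le4\mathcal H_j,\\
\int_{B_{2\rho}}\mathsf w_0|\nabla g|^2\dx=o(1).
\end{gathered}
\end{equation}

\smallskip
\emph{The vertical estimate.} Use \eqref{diff} with $l=2n+1$ and $\psi=\eta^6$. The commutator terms vanish, and $\sigma$ is paired only with $X\eta$. Hence
$$
\mathbf T\le c\int\eta^5\big(|X\eta||T\sigma|+\mathsf w_0|\nabla\eta||T\nabla v|\big)|Tv|\dx .
$$
The Cauchy--Schwarz inequality and \eqref{pw} give
\begin{equation}\label{vert}
\mathbf T^2\le c\,\mathbf T'\big(\rho^{-2}\mathbf H+o(1)\big),\qquad\text{and so}\qquad \mathbf T\le c\rho^{-2}\mathbf H+o(1).
\end{equation}

\smallskip
\emph{The horizontal estimate.} Use \eqref{diff} with $\psi=\eta^4$, and sum over $l\le2n$. The left-hand side is at least $\mathbf H/c$. By \eqref{pw}, the terms on the right that contain $b$ are at most $o(1)(\mathbf H+\mathbf T)^{1/2}$. The remaining terms, with $i,l\le2n$, are of three types:
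$$
\mathrm{(I)}=\int X_i\psi\,X_l\sigma_i\cdot X_lg\dx,\quad
\mathrm{(II)}=\int\psi\,X_l\sigma_i\cdot Tg\dx,\quad
\mathrm{(III)}=\int\psi\,T\sigma_i\cdot X_lg\dx .
$$
We claim that
\begin{equation}\label{three}
|\mathrm{(I)}|+|\mathrm{(II)}|+|\mathrm{(III)}|\le c\big(\rho^{-1}\mathbf H^{1/2}+\mathbf T^{1/2}\big)\mathbf G^{1/2}+c\rho^{-2}\mathbf G .
\end{equation}

Suppose first that $p\ge2$. We keep the derivatives on $\sigma$. Since $T$ and $X_l$ commute,
$$
\mathrm{(II)}=\int T\sigma_i\cdot X_l(\psi g)\dx-\int T\psi\,X_l\sigma_i\cdot g\dx .
$$
This identity holds for smooth maps, and by density for $\sigma\in W^{1,q'}_{\loc}$ and $g\in W^{1,q}$. The left-hand side of \eqref{three} is therefore at most
$$
c\int\eta^3\big(\rho^{-1}|X\sigma|+|T\sigma|\big)\big(|Xg|+|g|/\rho\big)\dx .
$$
We have $\mathsf w\le c(\mu_j+|\xi|)^{p-2}+c|Xg|^{p-2}$. Young's inequality, the Poincar\'e inequalities in $L^2$ and $L^p$, and \eqref{V} yield
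$$
\int_{B_{2\rho}}\mathsf w\big(|Xg|+|g|/\rho\big)^2\dx\le c\int_{B_{2\rho}}\big[(\mu_j+|\xi|)^{p-2}|Xg|^2+|Xg|^p\big]\dx\le c\,\mathbf G .
$$
Now \eqref{three} follows from \eqref{pw} and the Cauchy--Schwarz inequality.

Suppose next that $p<2$. Then $q=2$ and $v\in W^{2,2}_{\loc}$, so we can move all derivatives off $\sigma$. Using $|Tv|\le2|XXv|$, the left-hand side of \eqref{three} is at most
$$
c\int_{B_{2\rho}}|\sigma|\Big[\rho^{-2}|Xg|+\eta^3\big(\rho^{-1}|XXv|+|TXv|\big)\Big]\dx .
$$
By \eqref{V} and $p<2$,
$$|\sigma||Xg|\le c|V_j(Xv)-V_j(\xi)|^2,\qquad |\sigma|\le c\,\mathsf w^{1/2}|V_j(Xv)-V_j(\xi)|.$$
This gives \eqref{three} again.

Finally, $\mathbf G$ is bounded as $j\to\infty$. Inserting \eqref{vert} in \eqref{three} and using Young's inequality, we obtain
\begin{equation}\label{cacc}
\mathbf H+\rho^2\mathbf T\le c\rho^{-2}\mathbf G+o(1).
\end{equation}

\subsection{Step 4: Passing to the limit}
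\begin{proposition}\label{p1}
Let $u$ solve \eqref{sys} under \eqref{ass}, and let $B_R\Subset\Omega$. Then $V(Xu)\in W^{1,2}_{\loc}(B_R)$. There is a Radon measure $\lambda$ on $B_R$, with $|TV(Xu)|^2\dx\le c\lambda$, such that for every ball $B_{2\rho}=B_{2\rho}(x_0)\subset B_R$,
\begin{gather}
\rho^{2-Q}\int_{B_\rho}|XV(Xu)|^2\dx+\rho^{4-Q}\lambda(B_\rho)\le c\,\Phi(x_0,2\rho),\label{rev}\\
\lambda(B_\rho)^2\le c\rho^{Q-4}\,\Phi(x_0,2\rho)\,\lambda(B_{2\rho}\setminus B_\rho).\label{hole}
\end{gather}
\end{proposition}
\begin{proof}
Choose $\xi$ with $V(\xi)=(V(Xu))_{B_{2\rho}}$. By \eqref{conv}, $\mathbf G\to|B_{2\rho}|\Phi(x_0,2\rho)$. So \eqref{cacc} bounds $\mathcal H_j$ and $\mathcal T_j$ in $L^1_{\loc}(B_R)$. Let $\lambda$ be a weak$^*$ limit of a subsequence of the measures $\mathcal T_j\dx$.

We have $|XV_j(Xu_j)|^2\le c\mathcal H_j$ and $|TV_j(Xu_j)|^2\le c\mathcal T_j$. Lower semicontinuity and \eqref{cacc} then give all the assertions except \eqref{hole}. The support of $\nabla\eta$ is a compact subset of $B_{2\rho}\setminus B_\rho$, so $\limsup_j\mathbf T'\le\lambda(B_{2\rho}\setminus B_\rho)$. Also $\lambda(B_\rho)\le\liminf_j\mathbf T$. Hence \eqref{hole} follows from \eqref{vert} and \eqref{cacc}.
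\end{proof}

\subsection{Step 5: Decay up to a vertical remainder}
Fix $\kappa>0$ such that $B_{1/2}\cdot(0,h)\subset B_{3/4}$ for $|h|\le\kappa$. We measure the vertical oscillation of $u$ by
$$
\omega(x_0,\rho):=\frac1\rho\,\mint_{-\kappa\rho^2}^{\kappa\rho^2}\mint_{B_{\rho/2}(x_0)}|\tau_hu|\dx\,\mathrm dh .
$$

\begin{proposition}\label{p2}
There are $\theta\in(0,1/4]$ and $c$, depending only on $n,N,p,\nu,L$, such that the following holds for every $B_\rho(x_0)\Subset\Omega$.
\begin{itemize}
\item[(a)] If $n=1$ and $u$ solves \eqref{sys} under \eqref{ass}, then
$$\Phi(x_0,\theta\rho)\le\tfrac14\Phi(x_0,\rho)+c\int_{B_{\rho/2}(x_0)}|TV(Xu)|^2\dx .$$
\item[(b)] If $n\ge1$ and $u$ solves \eqref{plap}, then
$$\Phi(x_0,\theta\rho)\le\tfrac14\Phi(x_0,\rho)+c\,(|\xi|+\omega)^{p-2}\omega^2,$$
where $\omega=\omega(x_0,\rho)$ and $V(\xi)=(V(Xu))_{B_\rho(x_0)}$. The last term is zero if $\omega=0$.
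\end{itemize}
\end{proposition}
\begin{proof}
By translation and scaling we take $x_0=0$ and $\rho=1$; in (a) this uses $Q=4$. Fix a cylinder $\mathcal C=D_{r_0}\times(-r_0^2,r_0^2)\subset B_{1/2}$, and $r_1>0$ with $B_{r_1}\subset\mathcal C$. The number $\theta$ is chosen below, independently of any sequence.

Suppose that the inequality fails with $c=k$ for solutions $u_k$, $k\in\mathbb N$. In (a), the vector field and $\mu$ may depend on $k$. Denote the excess of $u_k$ by $\Phi_k$. Necessarily $\Phi_k(1)>0$, and we set
$$
W_k:=\Phi_k(1)^{-1/2}\big(V(Xu_k)-(V(Xu_k))_{B_1}\big).
$$
Since $\Phi_k(\theta)\le\theta^{-Q}\Phi_k(1)$, the remainder divided by $\Phi_k(1)$ tends to zero. By Proposition \ref{p1}, the maps $W_k$ are bounded in $W^{1,2}_{\loc}(B_1)$. Along a subsequence, $W_k\to W$ in $L^2_{\loc}(B_1)$, and
\begin{equation}\label{contra}
\mint_{B_1}|W|^2\dx\le1,\qquad\mint_{B_\theta}|W-(W)_{B_\theta}|^2\dx\ge\tfrac14 .
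\end{equation}
We shall show that $W$ depends only on $y$ in $\mathcal C$, and that Lemma \ref{l3} applies on $D_{r_1}$, possibly after a linear change of $W$ with bounds depending only on $p$. The second integral in \eqref{contra} is then at most $c_*\theta^{2\alpha_0}$ for $\theta\le r_1/2$, where $c_*$ and $\alpha_0$ depend only on $n,N,p,\nu,L$. Choosing $\theta\le\min\{r_1/2,1/4\}$ with $c_*\theta^{2\alpha_0}<1/4$ gives a contradiction.

\smallskip
\emph{Proof of} (a). Here $TW_k\to0$ in $L^2(B_{1/2})$, so $W=W(y)$ in $\mathcal C$. By lower semicontinuity, \eqref{rev} gives
$$\int_{B_r}|XW|^2\dx\le cr^{-2}\int_{B_{2r}}|W-(W)_{B_{2r}}|^2\dx$$
for all balls $B_{2r}\subset\mathcal C$. Take centres of the form $(y_0,0)$ and use \eqref{slice}. We obtain condition (a) of Lemma \ref{l3} on $D_{r_1}$.

\smallskip
\emph{Proof of} (b). Multiplying $u_k$ by a constant, we assume that $\Phi_k(1)=1$. Then
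\begin{equation}\label{small}
(|\xi_k|+\omega_k)^{p-2}\omega_k^2\to0 .
\end{equation}

Assume first that $\xi_k$ is bounded, and pass to a subsequence along which it converges. Then $\omega_k\to0$ by \eqref{small}, and $V(Xu_k)$ converges in $L^2_{\loc}$. After subtracting constants, $u_k$ converges in $HW^{1,p}_{\loc}(B_1)$ to a solution $\bar u$ of \eqref{plap}, and $W-V(X\bar u)$ is constant. Since $\omega_k\to0$, we have $\bar u=\bar u(y)$ in $\mathcal C$. Thus Lemma \ref{l3}(b) applies.

Otherwise we may assume that $t_k:=|V(\xi_k)|=|\xi_k|^{p/2}\to\infty$ and $E_k:=V(\xi_k)/t_k\to E$. In this case \eqref{small} implies $|\xi_k|^{(p-2)/2}\omega_k\to0$. Indeed, for $p<2$ it first forces $\omega_k\le|\xi_k|$ for large $k$.

Let $a(z)=|z|^{p-2}z$, $G_1=V^{-1}$ and $G_2=a\circ V^{-1}$. These maps are smooth away from the origin. The last two are homogeneous, of degrees $2/p<2$ and $2/p'<2$. Hence
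$$|G_i(E_k+\zeta)-G_i(E_k)-\partial G_i(E_k)\zeta|\le c|\zeta|^2\qquad\text{for all }\zeta,$$
and consequently
\begin{equation}\label{lin}
t_k\big[G_i(E_k+W_k/t_k)-G_i(E_k)\big]\to\partial G_i(E)W\qquad\text{in }L^1_{\loc}(B_1).
\end{equation}
For $i=1$, the left-hand side is $Xg_k$, where $g_k=|\xi_k|^{(p-2)/2}(u_k-\xi_ky)$. For $i=2$, it is a constant multiple of $a(Xu_k)-a(\xi_k)$, and so has zero horizontal divergence.

After subtracting constants, the Poincar\'e inequality gives $g_k\to g$ in $L^1_{\loc}$, with $Xg=\partial G_1(E)W$. By the chain rule and \eqref{lin}, the field $\partial a(e)Xg$ has zero horizontal divergence, where $e=G_1(E)$ has unit length. Since $\tau_hg_k=|\xi_k|^{(p-2)/2}\tau_hu_k$, we have $g=g(y)$ in $\mathcal C$. The matrix $\partial a(e)$ is symmetric with eigenvalues $1$ and $p-1$, and $\partial G_1(E)$ has eigenvalues $1$ and $2/p$. Thus Lemma \ref{l3}(c) applies to $\partial G_1(E)W$.
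\end{proof}

\subsection{Step 6: Proof of Theorem \ref{t1}}
Let $n=1$, so that $Q=4$. Take $\lambda$ from Proposition \ref{p1} on $B_R=B_R(x_0)$, and put
$$
\rho_k=\theta^kR,\qquad\Phi_k=\Phi(x_0,\rho_k),\qquad\lambda_k=\lambda(B_{\rho_k/2}).
$$
Proposition \ref{p2}(a) gives
\begin{equation}\label{it1}
\Phi_{k+1}\le\tfrac14\Phi_k+c_1\lambda_k .
\end{equation}
Apply \eqref{hole} with $\rho=\rho_k/4\ge\rho_{k+1}/2$. Since $\Phi(x_0,\rho_k/2)\le16\Phi_k$, we find
$$\lambda_{k+1}^2\le c\,\Phi_k(\lambda_k-\lambda_{k+1}).$$
Set $\delta=1/(8c_1)$. Young's inequality gives $\lambda_{k+1}\le\delta\Phi_k+c_2(\lambda_k-\lambda_{k+1})$. With $\epsilon=1/(1+c_2)$, this is
\begin{equation}\label{it2}
\lambda_{k+1}\le(1-\epsilon)\lambda_k+\epsilon\delta\Phi_k .
\end{equation}
Let $Y_k=\lambda_k+4\epsilon\delta\Phi_k$. Since $4\delta c_1=1/2$, inequalities \eqref{it1} and \eqref{it2} yield
$$
Y_{k+1}\le(1-\epsilon/2)\lambda_k+2\epsilon\delta\Phi_k\le(1-\epsilon/2)Y_k .
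$$
By \eqref{rev}, $Y_0\le c\Phi_0$. Hence $\Phi_k\le c(1-\epsilon/2)^k\Phi_0$, which gives \eqref{main}. Campanato's theorem shows that $V(Xu)$ is locally H\"older continuous, and therefore so is $Xu$. \qed

\subsection{Step 7: Proof of Theorem \ref{t2}}
Fix a compact set $K\subset\Omega$.\smallskip
\emph{Claim.} Let $r\in[p,\infty]$, and suppose that
\begin{equation}\label{om}
\|\omega(\cdot,\rho)\|_{L^r(K)}\le H\rho^\delta\qquad\text{for all }\rho\le\rho_0,
\end{equation}
with some $\delta>0$ and some small $\rho_0\le1$. Then $Xu\in L^r(K)$. If $r=\infty$, then $Xu$ is H\"older continuous in the interior of $K$.

\smallskip
To prove the claim, put $\rho_k=\theta^k\rho_0$ and $s=\delta\min\{1,p/2\}$. For $x\in K$, define
$$
E_k(x)=\Phi(x,\rho_k)^{1/2},\quad A_k(x)=|(V(Xu))_{B_{\rho_k}(x)}|,\quad M_k(x)=\big(\rho_k^{-\delta}\omega(x,\rho_k)\big)^{p/2}.
$$
In the notation of Proposition \ref{p2}(b), $A_k=|\xi|^{p/2}$. The quantity $(|\xi|+\omega)^{(p-2)/2}\omega$ is at most $\omega^{p/2}$ when $p\le2$, and at most $c(A_k^{1-2/p}\omega+\omega^{p/2})$ when $p>2$. By Young's inequality, in both cases it is at most $c\rho_k^s(A_k+M_k)$. Therefore, pointwise on $K$,
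$$
E_{k+1}\le\tfrac12E_k+c\rho_k^s(A_k+M_k),\qquad A_{k+1}\le A_k+cE_k .
$$
Take norms in $L^{2r/p}(K)$. The norm of $M_k$ is at most $H^{p/2}$, and $A_0,E_0$ are bounded functions. By Lemma \ref{l2}, the norms of $A_k$ stay bounded and those of $E_k$ decay geometrically. Since $A_k\to|Xu|^{p/2}$ almost everywhere, $Xu\in L^r(K)$. When $r=\infty$, Campanato's theorem applies. The claim is proved.

Now let $u\in N_T^{\gamma,m}$. Minkowski's inequality and the right invariance of the measure give \eqref{om} with $r=m$ and $\delta=2\gamma-1$. H\"older's inequality gives \eqref{om} with $r=\infty$ and $\delta=2\gamma-1-Q/m$. This proves the first two assertions.

Conversely, suppose that $Xu\in C^{0,\alpha}_{\loc}$. Integrate $Xu-Xu(x)$ along the four segments of Lemma \ref{l1}(a), whose horizontal displacements add up to zero. This gives $|\tau_hu(x)|\le C|h|^{(1+\alpha)/2}$ locally. \qed

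\subsection{Step 8: Powers of vertical differences}
Let $u$ solve \eqref{plap}, and define $\beta_0\in(0,\infty]$ and $\varsigma\in(0,p]$ by
$$
\beta_0+2=\frac{2p}{(\sqrt{p-1}-1)^2},\qquad\varsigma=\min\{2,p^2/2\}.
$$
An elementary computation shows that $0\le\beta<\beta_0$ is equivalent to
\begin{equation}\label{cordes}
\Big(\frac{p-2}p\Big)^2+\Big(\frac\beta{\beta+2}\Big)^2<1 .
\end{equation}
In this step and the next, $C$ may depend on $u$, on the exponents and on the compact sets involved, but not on $h$.

\begin{lemma}\label{l4}
Let $0\le\beta<\beta_0$ and $m=p+\beta$. Assume that $Xu\in L^m_{\loc}$ and $u\in N_T^{\gamma,m}$. Then $f_h:=|\tau_hu|^{\beta/p}\tau_hu$ satisfies
$$\int_K\big(|f_h|^p+|Xf_h|^p\big)\dx\le C|h|^{\gamma(\beta+\varsigma)}$$
for every compact $K\subset\Omega$ and all small $h$.
\end{lemma}
\begin{proof}
Let $\Pi$ and $P$ be orthogonal projections of $\R^{N\times2n}$. We have $I+(p-2)\Pi=\frac p2(I+\frac{p-2}p\mathcal R)$, where $\mathcal R=2\Pi-I$ is an isometry. So this matrix turns any vector by an angle of at most $\arcsin(|p-2|/p)$. Likewise, $I+\beta P$ turns any vector by at most $\arcsin(\beta/(\beta+2))$. By \eqref{cordes} the two angles add up to less than $\pi/2$. Hence
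\begin{equation}\label{angle}
(I+(p-2)\Pi)\zeta\cdot(I+\beta P)\zeta\ge C^{-1}|\zeta|^2 .
\end{equation}

Put $w=\tau_hu$, $\mathsf D=|Xu|+|Xu(y,t+h)|$ and $w_k=\min\{|w|,k\}$. Integrands are understood to vanish where $\mathsf D=0$. With $z_s=Xu+sXw$, we have
$$
\tau_h\big(|Xu|^{p-2}Xu\big)=\int_0^1|z_s|^{p-2}\big(I+(p-2)\Pi_s\big)\,\mathrm ds\;Xw,
$$
where $\Pi_s$ is the projection onto $z_s$, and $\int_0^1|z_s|^{p-2}\,\mathrm ds\approx\mathsf D^{p-2}$. Moreover, $X(w_k^\beta w)=w_k^\beta(I+\beta P)Xw$. Here $P$ projects each column onto $w$ where $0<|w|<k$, and $P=0$ elsewhere.

Vertical translations preserve \eqref{plap}, so the field $\tau_h(|Xu|^{p-2}Xu)$ has zero horizontal divergence. Test it with $\eta^2w_k^\beta w$, where $\eta$ is a cut-off function equal to one on $K$. By \eqref{angle},
$$
\int\eta^2w_k^\beta\mathsf D^{p-2}|Xw|^2\dx\le C\int\eta|X\eta|\,w_k^\beta\mathsf D^{p-2}|Xw||w|\dx .
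$$
Below, norms are taken over the support of $\eta$.

If $p\ge2$, then $|Xw|^p\le\mathsf D^{p-2}|Xw|^2$. Young's and H\"older's inequalities give
$$
\int_Kw_k^\beta|Xw|^p\dx\le C\|\mathsf D\|_{L^m}^{p-2}\|w\|_{L^m}^{\beta+2}.
$$
If $p<2$, then $\mathsf D^{p-2}|Xw|\le(\mathsf D^{p-2}|Xw|^2)^{1/p'}$ and $\eta\le\eta^{2/p'}$. Young's inequality gives $\int_Kw_k^\beta\mathsf D^{p-2}|Xw|^2\dx\le C\|w\|_{L^m}^m$. By H\"older's inequality,
$$
\int_Kw_k^\beta|Xw|^p\dx\le C\|w\|_{L^m}^{mp/2}\big(\|w\|_{L^m}^\beta\|\mathsf D\|_{L^m}^p\big)^{1-p/2}\le C\|w\|_{L^m}^{\beta+p^2/2}.
$$
In both cases we let $k\to\infty$. The lemma follows, since $|Xf_h|^p\le C|w|^\beta|Xw|^p$, $|f_h|^p=|w|^m$ and $m\ge\beta+\varsigma$.
\end{proof}

\subsection{Step 9: Interpolation and proof of Theorem \ref{t3}}
The left-hand side of \eqref{range} decreases for $p>2$, and is smaller than $8$ at $p=6$. So \eqref{range} implies $p<6\le Q$. We set
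$$
\chi=\frac Q{Q-p},\qquad\gamma_*=\begin{cases}1&\text{if }p\le4,\\[2pt] \dfrac p{2(p-2)}&\text{if }p>4.\end{cases}
$$
Note that $\gamma_*>1/2$. Suppose that $Xu\in L^m_{\loc}$, where $m=p+\beta$ and $0\le\beta<\beta_0$. We claim that
\begin{equation}\label{boot}
u\in N_T^{\gamma,m}\cap N_T^{\gamma(\beta+\varsigma)/m,\ \chi m}\qquad\text{for all }\gamma\in[0,\gamma_*).
\end{equation}

Let $\bar\gamma$ be the supremum of the exponents $\gamma\le1$ such that $u\in N_T^{\gamma,m}$. By Lemma \ref{l1}(a), $\bar\gamma\ge1/2$. Take $\gamma<\bar\gamma$. The elementary inequality $|\tau_h^2u|^m\le C|\tau_hf_h|^p$, together with Lemmas \ref{l1}(a) and \ref{l4}, gives
$$\|\tau_h^2u\|^m_{L^m(K)}\le C|h|^{\gamma(\beta+\varsigma)+p/2}.$$
By Lemma \ref{l1}(b), either $\bar\gamma=1$ or $\bar\gamma m\ge\bar\gamma(\beta+\varsigma)+p/2$. The second alternative reads $\bar\gamma(p-\varsigma)\ge p/2$. In either case $\bar\gamma\ge\gamma_*$. This proves the first inclusion in \eqref{boot}. The second follows from Lemma \ref{l4} and the Sobolev embedding applied to $f_h$.

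We now interpolate the two spaces in \eqref{boot}. Fix $\gamma\in(1/2,\gamma_*)$, and then $\vartheta>0$ with $(1-\vartheta)\gamma>1/2$. Lemma \ref{l1}(c) gives $u\in N_T^{(1-\vartheta)\gamma,\chi_0m}$, where $\chi_0>1$ is independent of $m$. By Theorem \ref{t2}, $Xu\in L^{\chi_0m}_{\loc}$. Starting from $m=p$, we reach any $m<p+\beta_0$ in finitely many steps. Thus \eqref{boot} holds for every $\beta\in[0,\beta_0)$.

Finally, we apply the second assertion of Theorem \ref{t2} to the second space in \eqref{boot}. Its hypothesis is $2\gamma(\beta+\varsigma)/m-1>(Q-p)/m$, that is,
$$
2\gamma(\beta+\varsigma)-\beta>Q .
$$
For $\gamma=\gamma_*$ this becomes
$$
\beta+2>\begin{cases}2n+4-p^2&\text{if }p<2,\\ 2n&\text{if }2\le p\le4,\\ n(p-2)&\text{if }p>4.\end{cases}
$$
By \eqref{range}, this holds for some $\beta\in[0,\beta_0)$. The hypothesis is then satisfied for $\gamma<\gamma_*$ close to $\gamma_*$, and $Xu$ is locally H\"older continuous. \qed

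\section{More on the first Heisenberg group}\label{more}
We first prove Corollary \ref{c1}. Given $B=B_\rho(x_0)\Subset\Omega$, let $v\in u+HW_0^{1,p}(B,\R^N)$ solve the system with the frozen field $a(x_0,\cdot)$. Testing both systems with $u-v$ gives
$$
\int_B|V(Xu)-V(Xv)|^2\dx\le c\rho^{\alpha_1}\int_B(\mu+|Xu|)^{p-1}|Xu-Xv|\dx .
$$
We have $|Xu-Xv|^p\le c|V(Xu)-V(Xv)|^2+c(\mu+|Xu|)^p$. For small $\rho$, Young's inequality and reabsorption therefore yield
$$
\mint_B|V(Xu)-V(Xv)|^2\dx\le c\rho^{\alpha_1}\mint_B\big(1+|V(Xu)|^2\big)\dx .
$$
Apply \eqref{main} to $v$, and choose $\theta$ small in terms of the constants there. With $E_k$ and $A_k$ defined as in Step 7, we obtain
$$
E_{k+1}\le\tfrac12E_k+c\rho_k^{\alpha_1/2}(A_k+E_k+1),\qquad A_{k+1}\le A_k+cE_k .
$$
Lemma \ref{l2} and Campanato's theorem complete the proof.

It remains to show that Theorem \ref{t1} does not extend to $n\ge2$. \v Sver\'ak and Yan \cite{SY} constructed a smooth, uniformly convex integrand $F$ on $\R^{5\times3}$, with bounded second derivatives, which has a non-Lipschitz minimizer $U$. Split $z=(z',z'')\in\R^{5\times3}\times\R^{5\times(2n-3)}$, and set $a(z)=(\partial F(z'),z'')$. This field satisfies \eqref{ass} with $p=2$. The map $u(y,t)=U(y_1,y_2,y_3)$ solves \eqref{sys}, and its horizontal gradient is not locally bounded. Hence all systems satisfying \eqref{ass} are everywhere regular in $\He^n$ if and only if $n=1$.

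\end{document}
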